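\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\newcommand{\nt}[1]{\|#1\|_2}
\newcommand{\nL}[1]{\|#1\|_{L^2}}
\newcommand{\nF}[1]{\|#1\|_{F}}

\begin{document}

\begin{center}
{\bf\LARGE From Privacy to Kolmogorov:\\[4pt]
Instance-Optimal Rates for Private Query Release}

\vspace*{.2in}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
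Releasing the average of $n$ points from a known set $\X\subset\R^d$, or
equivalently answering a workload of linear queries, is a basic task of
private data analysis. Under concentrated differential privacy, earlier
general upper and lower bounds on the sample size needed for Euclidean
error $\alpha$ differ either by a factor $\Delta/\alpha$, where $\Delta$
is the diameter of $\X$, or by a power of $\log|\X|$. We close this gap.
For every compact $\X$, we determine the sample size up to a constant
rescaling of $\alpha$ and a power of $\log(\Delta/\alpha)$, with no loss
depending on $d$ or $|\X|$. The answer interpolates between the
Kolmogorov widths and the metric entropy of $\X$, and for finite $\X$ it
is attained in polynomial time. For the lower bound, we show that any
accurate private mechanism forces a localized Gaussian width to be small,
and that a small localized Gaussian width is always explained by a
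low-dimensional projection.
\end{abstract}

\section{Introduction}

Answering linear queries is one of the oldest problems in differential
privacy~\cite{DMNS}. Histograms, contingency tables, covariance matrices
and gradients of empirical risks are all averages of vectors drawn from a
known set $\X\subset\R^d$, which encodes the workload. The number of
records needed to release such an average is well understood for the
hardest workloads of a given size~\cite{BLR,HR,BUV}. Particular workloads
can be far easier. A line of work begun by Hardt and Talwar~\cite{HT}
therefore asks for the sample size of \emph{each} workload, together with
a mechanism that attains it.

We study this question for Euclidean error and $\rho$-concentrated
differential privacy~\cite{DR,BS}. The strongest general results that we
know of are of two kinds. Nikolov, Talwar and Zhang~\cite{NTZ} and
Nikolov~\cite{Nik}, working with approximate privacy, combine Gaussian
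noise with least squares. Their mechanisms are optimal up to factors that
include a power of $\log|\X|$. This loss is often polynomial in the
dimension, and it is unbounded for continuous sets. B{\l}asiok, Bun,
Nikolov and Steinke~\cite{BBNS} remove it by chaining. Let $N(s,\X)$ be
the covering number of $\X$ at scale $s$, and let $\Delta$ be its
diameter. Up to constant rescalings of $\alpha$ and powers of
$\log(\Delta/\alpha)$, they show that the sample size $n^*(\alpha)$
needed for error $\alpha$ satisfies
\begin{equation}\label{EqBBNS}
\sup_{s\ge\alpha}\frac{s}{\alpha}\sqrt{\log N(s,\X)}
\;\lesssim\;\sqrt{\rho}\;n^*(\alpha)\;\lesssim\;
\sup_{s\ge\alpha}\frac{s^2}{\alpha^2}\sqrt{\log N(s,\X)}.
\end{equation}
This solves the problem when $\alpha$ is a constant fraction of $\Delta$,
but it leaves a gap of order $\Delta/\alpha$ in general. Sharper results
are known at very high accuracy~\cite{ENU} and for unbiased
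mechanisms~\cite{NT}.

In this paper we close the gap in~\eqref{EqBBNS}, up to logarithms of
$\Delta/\alpha$, for all workloads and all accuracies. Our starting point
is an idea from the study of least squares over ellipses. Wei, Fang and
Wainwright~\cite{WFW} showed that, under regularity conditions, the
Gaussian width of an ellipse localized to a ball of radius $\delta$ is of
order $\delta\sqrt{k}$, where $k$ is a dimension read off from Kolmogorov
widths. In one direction, they split the set into a $k$-dimensional
projection and a residual. In the other, they show that the localized
width cannot be small unless such a projection exists. We use both
directions. The splitting gives our mechanism. A version of the converse
for arbitrary sets shows that every accurate private mechanism, whatever
its form, implies the existence of the projections that ours needs.

\subsection{Some motivating examples}

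Fix a compact set $\X\subset\R^d$ of Euclidean diameter $\Delta>0$. A
dataset is a tuple $D=(x_1,\dots,x_n)\in\X^n$, with mean $\bar x(D)$. A
mechanism $M$ maps $D$ to a random vector, and it has \emph{error at most
$\alpha$} if
\[
\E\nt{M(D)-\bar x(D)}^2\le\alpha^2\qquad\text{for all }D\in\X^n .
\]
We write $n^*(\alpha)$ for the smallest $n$ at which some $\rho$-private
mechanism, in the sense of Section~\ref{SecPriv}, has error at most
$\alpha$. Throughout the paper $\rho\in(0,1]$, and
\[
\nu:=n\sqrt{\rho}
\]
is the effective sample size.

\begin{example}[Grouped means]\label{ExGroup}
Each person belongs to one of $q$ groups and holds a unit vector in
$\R^p$. We wish to release the normalized total of every group, so that
$\X=\{e_i\otimes u \mid i\le q,\ \nt{u}=1\}$. The case $q=1$ is a sphere,
and the case $p=1$ is a signed histogram. A sphere in dimension $b$ and a
histogram with about $e^b$ cells give the same bounds
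in~\eqref{EqBBNS}. Yet for large $b$ the first needs $\nu$ of order
$\sqrt b/\alpha$, and the second needs $\nu$ of order $\sqrt b/\alpha^2$.
What separates the two sets is how well they can be approximated by
linear subspaces.
\end{example}

\begin{example}[Covariance matrices]\label{ExCov}
Releasing the second moment matrix of unit vectors in $\R^p$, in Frobenius
norm, corresponds to $\X=\{uu^\top\mid \nt{u}=1\}$. At accuracy
$\alpha=1/p$, the two sides of~\eqref{EqBBNS} are of order $p^{3/2}$ and
$p^{5/2}$. We will see that the truth is $p^2$ up to logarithms. Thus both
sides can be polynomially loose for the same workload.
\end{example}

\subsection{Organization}

Section~\ref{SecBack} collects the facts about privacy and widths that we
use. Section~\ref{SecMain} states the upper and lower bounds, and
Section~\ref{SecEx} evaluates them for several workloads. The main proofs
are in Section~\ref{SecProofs}. The appendices contain two auxiliary
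lemmas and the polynomial-time construction.

\section{Background}\label{SecBack}

Logarithms are natural unless a base is shown. The letters $c,C$ denote
positive universal constants that may change from line to line, while
numbered constants are fixed. We write $\Ball(R)$ for the Euclidean ball
of radius $R$ about the origin, and $\Pi_V$, $\Pi_V^\perp$ for the
orthogonal projections onto a subspace $V$ and its complement. The vector
$g$ is always standard Gaussian in $\R^d$, with law $\gamma$. For a random
vector $Y$, we set $\nL{Y}=(\E\nt{Y}^2)^{1/2}$.

\subsection{Concentrated privacy}\label{SecPriv}

A mechanism satisfies \emph{$\rho$-zero-concentrated differential
privacy}, or is \emph{$\rho$-private} for short, if the R\'enyi divergence
of each order $a>1$ between $M(D)$ and $M(D')$ is at most $a\rho$ whenever
$D$ and $D'$ differ in one entry. We need two facts from Bun and
Steinke~\cite{BS}.
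\begin{enumerate}
\item[(P1)] If changing one entry of $D$ moves $f(D)\in\R^d$ by at most
$\delta$, then $f(D)+\sigma g$ is $\delta^2/(2\sigma^2)$-private. Privacy
parameters add under composition and are preserved by post-processing.
\item[(P2)] If $M$ is $\rho$-private and $D,D'$ differ in at most $h$
entries, then $\KL(M(D)\,\|\,M(D'))\le\rho h^2$.
\end{enumerate}

\subsection{Gaussian width}

For a bounded set $T$, its Gaussian width is
$\G(T)=\E\sup_{t\in T}\ip{g}{t}$. Its covering number $N(s,T)$ is the
least number of closed Euclidean balls of radius $s$, with arbitrary
centers, that cover it. If a finite set $T$ lies in $\Ball(R)$, then
$\G(T)\le R\sqrt{2\log|T|}$. If its points are at mutual distance at least
$\delta$, then Sudakov's minoration~\cite{LT} gives
\begin{equation}\label{EqSud}
\G(T)\ge c_0\,\delta\sqrt{\log|T|}
\end{equation}
for a universal constant $c_0>0$.

We also use Talagrand's transportation inequality~\cite{Tal}. For any law
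$\mu$ on $\R^d$, there is a coupling of $U\sim\mu$ and $g'\sim\gamma$ such
that
\begin{equation}\label{EqTal}
\E\nt{U-g'}^2\le2\,\KL(\mu\,\|\,\gamma).
\end{equation}
Applying this to the conditional law of $g$ given any random variable $Y$,
and comparing means, yields
\begin{equation}\label{EqMean}
\nL{\E[g\mid Y]}^2\le2\,I(g;Y),
\end{equation}
where $I(\cdot\,;\cdot)$ is mutual information.

\subsection{Kolmogorov width}

We use the affine form of the Kolmogorov width~\cite{Pinkus},
\[
\W_k(T)=\min_{\dim V\le k}\ \min_{y\in\R^d}\ \max_{t\in T}
\nt{\Pi_V^\perp(t-y)} .
\]
Thus $\W_k(T)\le s$ exactly when $N(s,\Pi_V^\perp T)=1$ for some subspace
$V$ of dimension at most $k$. More generally, $N(s,\Pi_V^\perp T)$ is the
number of translates of $V$ needed to approximate $T$ within distance $s$.

\section{Main results}\label{SecMain}

We first define the quantity that governs the sample size, and then state
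the two bounds.

\subsection{Between Kolmogorov width and metric entropy}

For $\alpha>0$, define
\begin{equation}\label{EqPsi}
\Psi(\alpha):=\sup_{s\ge\alpha}\ \min_{V}\
\Big\{\frac{s}{\alpha}\sqrt{\dim V}
+\frac{s^2}{\alpha^2}\sqrt{\log N(s,\Pi_V^\perp\X)}\Big\},
\end{equation}
where $V$ ranges over the linear subspaces of $\R^d$. We call the
expression in braces the \emph{cost} of $V$ at scale $s$. Scales
$s\ge\Delta$ contribute nothing. The choice $V=\{0\}$ gives the right side
of~\eqref{EqBBNS}. At the other extreme, an optimal Kolmogorov subspace
with $\W_k(\X)\le s$ has cost at most $(s/\alpha)\sqrt k$.

\subsection{Upper bound on the sample size}

\begin{theorem}\label{ThmUp}
Let $\alpha\in(0,\Delta)$ and $J=\lceil\log_2(\Delta/\alpha)\rceil$. If
\[
n\sqrt\rho\ \ge\ 52\,J^{5/2}\,\Psi(\alpha),
\]
then some $\rho$-private mechanism on $\X^n$ has error at most $2\alpha$.
\end{theorem}

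\noindent Section~\ref{SecPfUp} gives the proof. The mechanism decomposes
each record along dyadic scales, as in~\cite{BBNS}, and adds Gaussian
noise at each scale. It then leaves a low-dimensional component untouched
and denoises the residual by least squares, as in~\cite{NTZ}. These
ingredients are known. Our main result is that no other mechanism does
substantially better, for any workload.

\subsection{Lower bound on the sample size}

\begin{theorem}\label{ThmLow}
There are universal constants $C_0\ge24$ and $C$ with the following
property. Let $0<\alpha<\Delta/C_0$. If some $\rho$-private mechanism on
$\X^n$ has error at most $\alpha$, then
\[
n\sqrt\rho\ \ge\ \frac{\Psi(C_0\alpha)}{C\log^3(\Delta/\alpha)} .
\]
\end{theorem}

\noindent The proof, in Section~\ref{SecPfLow}, uses no property of the
mechanism other than its accuracy and (P2).

The link between privacy and the projections in~\eqref{EqPsi} is a
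localized Gaussian width. For a bounded set $T$ and $\ell,\lambda>0$, let
\begin{equation}\label{EqLoc}
\G_{\ell,\lambda}(T):=\sup\Big\{\E\ip{g}{Z}-\lambda\,\nL{\E[Z\mid g]}\Big\}.
\end{equation}
The supremum is over all joint laws of $(g,Z)$ in which $g\sim\gamma$, the
vector $Z$ takes finitely many values in $T$, and $I(g;Z)\le\ell$.
(Measuring Gaussian suprema by mutual information is an idea of Russo and
Zou~\cite{RZ}.) To interpret the definition, take a symmetric set
$A\subset T$ with $|A|\le e^\ell$. Any point of $\conv A$ is the mean of a
random element of $A$, so
\begin{equation}\label{EqLocInt}
\G\big(\conv A\cap\Ball(\delta)\big)\le\lambda\delta+\G_{\ell,\lambda}(T)
\qquad\text{for all }\delta>0 .
\end{equation}
Hence $\G_{\ell,\lambda}(T)$ controls the localized widths of the convex
hulls of all small subsets of $T$ at once. The first step toward
Theorem~\ref{ThmLow} is that privacy makes it small.

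\begin{proposition}[From privacy to Gauss]\label{PropA}
Suppose that some $\rho$-private mechanism on $\X^n$ has error at most
$\alpha$. Let $\Pi$ be an orthogonal projection, let $R>0$, and set
$T=\Pi(\X-\X)\cap\Ball(R)$. For every integer $1\le m\le n$ and every
$\ell>0$, with $\lambda=\sqrt{2m\ell}$, we have
\[
\G_{\ell,\lambda}(T)\ \le\ 4\alpha\lambda+\frac{2\nu}{m}\big(R+4\alpha\sqrt m\big).
\]
\end{proposition}

Splitting off a $k$-dimensional projection, as in~\cite[Thm.~1]{WFW},
gives a bound of the form~\eqref{EqLocInt} with $\lambda=\sqrt k$. The
second step is a converse to this observation.

\begin{proposition}[From Gauss to Kolmogorov]\label{PropB}
Let $T=-T\subset\Ball(R)$ contain the origin, and suppose that
$\G_{\ell,\lambda}(T)\le b$.
\begin{enumerate}
\item[(a)] There is a $d\times d$ matrix $B$ with Frobenius norm
$\nF{B}\le\lambda$ such that
\[
\G\big((I_d-B)A\big)\le2k\,\big(b+2^{-k}\lambda R\big)
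\]
for all integers $k\ge1$ and all nonempty sets $A=-A\subset T$ with
$|A|\le e^{\ell}$.
\item[(b)] For any matrix $B$ with $\nF{B}\le\lambda$, there is a subspace
$U$ with $\dim U\le4\lambda^2$ such that
$\nt{\Pi_U^\perp v}\le2\nt{(I_d-B)v}$ for all $v\in\R^d$.
\end{enumerate}
\end{proposition}

\noindent The two propositions are proved in Sections~\ref{SecPfA}
and~\ref{SecPfB}.

\subsection{Some consequences}

For $\alpha<\Delta/C_0$, Theorems~\ref{ThmUp} and~\ref{ThmLow} together
give
\begin{equation}\label{EqSand}
\frac{c\,\Psi(C_0\alpha)}{\sqrt\rho\,\log^3(\Delta/\alpha)}
\ \le\ n^*(\alpha)\ \le\
\Big\lceil\frac{C\log^{5/2}(\Delta/\alpha)\,\Psi(\alpha/2)}{\sqrt\rho}\Big\rceil .
\end{equation}
They also give a comparison that does not mention $\Psi$.

\begin{corollary}[Instance optimality]\label{CorOpt}
Let $\alpha<\Delta/C_0$, and suppose that some $\rho$-private mechanism
has error at most $\alpha$ with $n$ records. Then a $\rho$-private
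mechanism of the form in Section~\ref{SecPfUp} has error at most
$2C_0\alpha$ with any number
\[
n'\ge C\,n\log^{11/2}(\Delta/\alpha)
\]
of records. If $\X$ is finite, such a mechanism can be constructed from
$(\X,\alpha,\rho,n)$, and run, in expected time polynomial in $|\X|$, $d$
and $n'$.
\end{corollary}

\noindent The first assertion is Theorem~\ref{ThmUp} at accuracy
$C_0\alpha$, combined with Theorem~\ref{ThmLow}. The second is proved in
Appendix~\ref{AppAlg}; we count real arithmetic operations, and treat
singular value decompositions and convex quadratic programs as
polynomial-time primitives. In the corresponding result
of~\cite{BBNS}, the overhead is $\Delta/\alpha$ times a logarithmic
factor.

\section{Consequences for specific workloads}\label{SecEx}

We now evaluate $\Psi$ in several cases. By~\eqref{EqSand}, each
evaluation determines $\sqrt\rho\,n^*(\alpha)$ up to logarithmic factors.
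The symbol $\asymp$ hides universal constants only.

\subsection{Ellipses}

Let $\X=\{x\mid\sum_jx_j^2/\mu_j\le1\}$ with $\mu_1\ge\dots\ge\mu_d>0$,
and let $4\alpha^2\le\mu_1$. Then
\[
\frac1{4\alpha}\max_{k:\,\mu_k\ge4\alpha^2}\sqrt{k\mu_k}
\ \le\ \Psi(\alpha)\ \le\
\frac1{\alpha}\max_{k:\,\mu_k\ge\alpha^2}\sqrt{k\mu_k}.
\]
For the upper bound, take $V$ to be the span of the axes with
$\mu_j>s^2$. For the lower bound, take $s=\sqrt{\mu_k}/2$. Either
$\dim V\ge k/2$, or $\X\cap V^\perp$ contains a ball of radius $2s$ and
dimension at least $k/2$. In the latter case
$N(s,\Pi_V^\perp\X)\ge2^{k/2}$. For ellipses, then, the Kolmogorov widths
alone decide the rate.

\subsection{Well-spread workloads}

Both terms of~\eqref{EqPsi} matter for the next class of sets.

\begin{corollary}\label{CorSpread}
Suppose that a random vector $X\in\X$ has covariance at most $I_d/a$, and
that it lies in each ball of radius $1/2$ with probability at most
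$e^{-b}$, where $b\ge1$. Then
\[
\Psi(\alpha)\ge c\,\min\Big\{\frac{\sqrt a}{\alpha},\ \frac{\sqrt b}{\alpha^2}\Big\}
\qquad\text{for all }\alpha\le\tfrac14 .
\]
\end{corollary}

\begin{proof}
Take $s=1/4$. If $\dim V>a/32$, the first term of the cost is large
enough. Otherwise $\E\nt{\Pi_V(X-\E X)}^2\le1/32$, so that
$\nt{\Pi_V(X-\E X)}\le1/4$ with probability at least $1/2$. On this event,
$X$ is within distance $1/2$ of one of $N(s,\Pi_V^\perp\X)$ fixed points.
Hence $\log N(s,\Pi_V^\perp\X)\ge b-\log2\ge b/4$.
\end{proof}

We apply this with $u$ uniform on the unit sphere of $\R^p$, using the cap
bound $\mathbb P[\ip{u}{u'}\ge t]\le e^{-pt^2/2}$ for a fixed unit vector
$u'$. The matching upper bounds come from taking $V$ to be the whole space
or $\{0\}$. In both cases below $\alpha\le1/4$.

\paragraph{Grouped means:} In Example~\ref{ExGroup}, suppose that $p\ge8$
or $q\ge3$. The uniform law on $\X$ has $a=pq$ and $b=p/8+\log q$, while
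$N(s,\X)\le q(3/s)^p$ for $s\le1$. Therefore
\[
\Psi(\alpha)\asymp\min\Big\{\frac{\sqrt{pq}}{\alpha},\ \frac{\sqrt{p+\log q}}{\alpha^2}\Big\}.
\]

\paragraph{Covariance matrices:} In Example~\ref{ExCov} with $p\ge8$, the
matrix $uu^\top$ has $a=p(p+2)/2$ and $b=p/4-\log2$, while
$N(s,\X)\le(6/s)^p$ for $s\le1$. Therefore
\[
\Psi(\alpha)\asymp\min\Big\{\frac{p}{\alpha},\ \frac{\sqrt p}{\alpha^2}\Big\}.
\]
The known upper bounds for this problem~\cite{NTZ,DLY} are thus tight up
to logarithms at every small accuracy. At $\alpha=p^{-1/2}$ the rate is
$p^{3/2}$. The lower bound in~\eqref{EqBBNS} gives only $p$ there, and so
does the bound through Kolmogorov widths alone (Lemma~\ref{LemCoarse}
below).

\section{Proofs}\label{SecProofs}

We prove Theorem~\ref{ThmUp} first, then the two propositions, and finally
Theorem~\ref{ThmLow}.

\subsection{Proof of Theorem~\ref{ThmUp}}\label{SecPfUp}

Write $\Psi=\Psi(\alpha)$ and $s_j=2^j\alpha$. For $0\le j<J$,
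definition~\eqref{EqPsi} provides a subspace $V_j$, a finite set $F_j$ and
a map $p_j:\X\to F_j+V_j$ with
\begin{equation}\label{EqPairs}
\nt{x-p_j(x)}\le s_j,\qquad \dim V_j\le4^{-j}\Psi^2,\qquad
\log|F_j|\le16^{-j}\Psi^2 .
\end{equation}
Since $s_J\ge\Delta$, the same holds for $j=J$ with $V_J=\{0\}$ and
$F_J=\{x_0\}$, for a fixed $x_0\in\X$. For $0\le j<J$, put
\[
\phi_j=p_j-p_{j+1},\qquad W_j=V_j+V_{j+1},\qquad
T_j=\Pi_{W_j}^\perp\phi_j(\X).
\]
Then $\nt{\phi_j(x)}\le3s_j$ and $\dim W_j\le2\cdot4^{-j}\Psi^2$. Moreover
$T_j\subset\Pi_{W_j}^\perp(F_j-F_{j+1})$, so
$\log|T_j|\le2\cdot16^{-j}\Psi^2$.

\paragraph{The mechanism:} Let $\bar\phi_j=\frac1n\sum_i\phi_j(x_i)$ and
$\sigma_j=s_j\sqrt{18J}/\nu$. With independent standard Gaussian vectors
$g_j$, let $\widehat\phi_j$ be the Euclidean projection of
$\bar\phi_j+\sigma_jg_j$ onto the closed convex set $W_j+\conv T_j$. The
output is
\[
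M(D)=x_0+\sum_{j=0}^{J-1}\widehat\phi_j .
\]
Changing one record moves $\bar\phi_j$ by at most $6s_j/n$. By (P1), each
noisy average is $\rho/J$-private, and so $M$ is $\rho$-private.

\paragraph{Bounding the error:} We have $\bar\phi_j\in W_j+\conv T_j$, and
the projection acts separately on $W_j$ and $W_j^\perp$. On $W_j$, the
mean squared error is $\sigma_j^2\dim W_j$. On $W_j^\perp$, the optimality
condition for projections shows that the error vector $e$ satisfies
$\nt{e}^2\le\sigma_j\ip{g_j}{e}$. Hence $\E\nt{e}^2\le\sigma_j\G(T_j)$.
Adding the two parts gives
\[
\E\nt{\widehat\phi_j-\bar\phi_j}^2
\le\sigma_j^2\dim W_j+3s_j\sigma_j\sqrt{2\log|T_j|}
\le\alpha^2\Big(\frac{36J\Psi^2}{\nu^2}+\frac{26\sqrt J\,\Psi}{\nu}\Big)
\le\frac{\alpha^2}{J^2},
\]
where the last step uses $\nu\ge52J^{5/2}\Psi$. The vector
$x_0+\sum_j\bar\phi_j$ is the average of the points $p_0(x_i)$, so it is
within $\alpha$ of $\bar x(D)$. The triangle inequality in $L^2$ now gives
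$\nL{M(D)-\bar x(D)}\le2\alpha$. \qed

\subsection{Proof of Proposition~\ref{PropA}}\label{SecPfA}

Privacy limits the information released about \emph{independent} blocks of
records much more strongly than it does for dependent blocks. If we drew
$m$ blocks from the law of $Z$ given $g$, they would be dependent through
$g$. The next lemma, which is the main new ingredient, makes them
independent. The price is exactly the localization term
in~\eqref{EqLoc}.

\begin{lemma}[Decoupling]\label{LemDec}
Let $Z\in\R^d$ take finitely many values, and suppose that
$I(g;Z)\le\ell$. Put $w=\E\ip{g}{Z}$ and $\delta=\nL{\E[Z\mid g]}$. For
every $m\ge1$, there is a joint law of $(g,Z_1,\dots,Z_m)$ with
$g\sim\gamma$ such that:
\begin{enumerate}
\item[(a)] $Z_1,\dots,Z_m$ are independent, and each has the law of $Z$;
\item[(b)] $I(g;Z_1,\dots,Z_m)\le m\ell$;
\item[(c)] $\E\ip{g}{Z_j}\ge w-\delta\sqrt{2m\ell}$ for each $j$.
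\end{enumerate}
\end{lemma}

\noindent The lemma is proved in Appendix~\ref{AppDec}.

Fix a pair $(g,Z)$ that is admissible in~\eqref{EqLoc}, and apply the
lemma to it. Write $\mathbf Z=(Z_1,\dots,Z_m)$ and $S=\sum_jZ_j$. By
part~(c),
\begin{equation}\label{EqLowS}
\E\ip{g}{S}\ge m\,(w-\lambda\delta).
\end{equation}

We next use the mechanism to estimate $S$. For each value $z$ of $Z$, fix
points $x(z),x'(z)\in\X$ with $z=\Pi(x(z)-x'(z))$. Let
$h=\lfloor n/m\rfloor\ge n/(2m)$. Form a dataset $D$ whose $j$th block
consists of $h$ copies of $x(Z_j)$, and form $D'$ in the same way from the
points $x'(Z_j)$. Fill the remaining $n-mh$ entries of both with one fixed
point of $\X$. Run the mechanism on $D$ and on $D'$ with fresh independent
randomness, and set
\[
\widehat S=\frac nh\,\Pi\big(M(D)-M(D')\big).
\]
Then $g$ and $\widehat S$ are conditionally independent given $\mathbf Z$.
Since $S=\frac nh\Pi(\bar x(D)-\bar x(D'))$, we have
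\begin{equation}\label{EqErrS}
\nL{\widehat S-S}\le2n\alpha/h\le4m\alpha .
\end{equation}
We split
\[
\E\ip{g}{S}=\underbrace{\E\ip{g}{S-\widehat S}}_{E_1}
+\underbrace{\E\ip{g}{\widehat S}}_{E_2}.
\]

\paragraph{Bounding $E_1$:} By conditional independence, we may replace
$g$ with $\E[g\mid\mathbf Z]$. The Cauchy--Schwarz inequality, together
with~\eqref{EqMean}, part~(b) and~\eqref{EqErrS}, gives
\[
E_1\le\sqrt{2m\ell}\cdot4m\alpha=4m\alpha\lambda .
\]

\paragraph{Bounding $E_2$:} Changing $Z_j$ changes each dataset in at most
$h$ entries. By (P2) and data processing, the two resulting laws of
$\widehat S$ have Kullback--Leibler divergence at most $2\rho h^2$.
Convexity of the divergence then gives
$I(Z_j;\widehat S\mid Z_{-j})\le2\rho h^2$, where $Z_{-j}$ denotes all the
blocks but the $j$th. Because the blocks are independent,
$I(Z_j;\widehat S\mid Z_1,\dots,Z_{j-1})\le I(Z_j;\widehat S\mid Z_{-j})$.
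The chain rule yields
\[
I(g;\widehat S)\le I(\mathbf Z;\widehat S)\le2m\rho h^2\le2\nu^2/m .
\]
Independence also gives $\nL{S-\E S}\le R\sqrt m$. Using~\eqref{EqMean}
and~\eqref{EqErrS} once more, we find that
\[
E_2=\E\ip{\E[g\mid\widehat S]}{\widehat S-\E S}
\le\frac{2\nu}{\sqrt m}\big(R\sqrt m+4m\alpha\big)
=2\nu\big(R+4\alpha\sqrt m\big).
\]

Combining both bounds with~\eqref{EqLowS} and dividing by $m$ bounds
$w-\lambda\delta$ as claimed. \qed

\subsection{Proof of Proposition~\ref{PropB}}\label{SecPfB}

We first obtain a nonlinear substitute for the matrix $B$ by duality, and
then extract its linear part. The second step follows Pisier's proof of
the logarithmic bound on the $K$-convexity constant~\cite[Ch.~2]{Pisier}.

\paragraph{Duality:} Let $H=L^2(\gamma;\R^d)$, and let $\mathcal A$ be the
family of sets $A$ in part~(a). For $f\in H$, define
\[
p(f)=\sup_{A\in\mathcal A}\ \E\max_{a\in A}\ip{f(g)}{a}.
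\]
This is a seminorm, and $p(f)\le R\,\|f\|_H$. Let $\Theta\subset H$ be the
set of finite convex combinations of measurable maps, each of which takes
all its values in a single member of $\mathcal A$. Then $\Theta$ is convex
and symmetric, and $p(f)=\sup_{\theta\in\Theta}\ip{f}{\theta}_H$.

Given $\theta=\sum_iw_i\theta_i\in\Theta$, draw an index $\iota$ with
probabilities $w_i$, independently of $g$, and set $Z=\theta_\iota(g)$.
Then $\E[Z\mid g]=\theta(g)$. Given $\iota$, the vector $Z$ takes at most
$e^\ell$ values, so $I(g;Z)\le I(g;Z\mid\iota)\le\ell$. With $\mathrm{id}$
denoting the identity map, the hypothesis therefore implies
\[
\ip{\mathrm{id}}{\theta}_H-\lambda\|\theta\|_H\le b
\qquad\text{for all }\theta\in\Theta .
\]
The function $(z,\theta)\mapsto\ip{\mathrm{id}-z}{\theta}_H$ is affine and
weakly continuous in each argument, and closed balls of $H$ are weakly
compact. The minimax theorem~\cite{Sion} gives
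\[
\min_{\|z\|_H\le\lambda}p(\mathrm{id}-z)
=\sup_{\theta\in\Theta}\big\{\ip{\mathrm{id}}{\theta}_H-\lambda\|\theta\|_H\big\}\le b .
\]
Fix a minimizer $z$, and put $f=\mathrm{id}-z$.

\paragraph{Linearization:} Let $f=\sum_{r\ge0}f_r$ and $z=\sum_{r\ge0}z_r$
be the orthogonal decompositions by Hermite degree. The degree-one part of
$z$ has the form $z_1(x)=B^\top x$, with $\nF{B}=\|z_1\|_H\le\lambda$. Thus
$f_1(x)=(I_d-B)^\top x$, and $f_r=-z_r$ for $r\ge2$.

For $t\in[-1,1]$, Mehler's formula states that
\[
\sum_{r\ge0}t^rf_r(x)=\E f\big(tx+\sqrt{1-t^2}\,g'\big),\qquad g'\sim\gamma .
\]
By Jensen's inequality, $p(\sum_rt^rf_r)\le p(f)\le b$. For $|t|\le1/2$
and $k\ge1$, the sum of the terms with $r>k$ has $H$-norm at most
$2^{-k}\lambda$. Hence, for each $\theta\in\Theta$, the polynomial
$Q(t)=\sum_{r\le k}t^r\ip{f_r}{\theta}_H$ satisfies
\[
|Q(t)|\le b+2^{-k}\lambda R\qquad\text{for }|t|\le\tfrac12 .
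\]
Bernstein's inequality says that $|Q'(0)|\le2k\max_{|t|\le1/2}|Q(t)|$ for
every polynomial of degree at most $k$. Taking the supremum over $\theta$
gives $p(f_1)\le2k(b+2^{-k}\lambda R)$. This is part~(a), because
$p(f_1)=\sup_{A\in\mathcal A}\G((I_d-B)A)$.

\paragraph{Passing to a subspace:} For part~(b), let $U$ be spanned by the
right singular vectors of $I_d-B$ with singular value less than $1/2$.
Then $\nt{(I_d-B)v}\ge\frac12\nt{\Pi_U^\perp v}$ for all $v$. Each of
these orthonormal vectors $e$ has $\nt{Be}\ge1/2$, so
$\dim U\le4\nF{B}^2$. \qed

\subsection{Proof of Theorem~\ref{ThmLow}}\label{SecPfLow}

Assume that a $\rho$-private mechanism on $\X^n$ has error at most
$\alpha$. We treat coarse and fine scales separately. At coarse scales,
Kolmogorov widths suffice. The next lemma is a variant of the lower bounds
in~\cite{NTZ}, and Appendix~\ref{AppCoarse} gives a short proof.

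\begin{lemma}\label{LemCoarse}
If $\Delta>4\alpha$, then $\nu\ge1$, and
$\W_{k-1}(\X)\le8\nu\alpha/\sqrt k$ for every integer $1\le k\le\nu$.
\end{lemma}

At fine scales, we repeatedly halve diameters.

\begin{lemma}\label{LemHalf}
There is a universal constant $C_0\ge24$ such that the following holds.
Let $V$ be a subspace, and let $R=r\alpha$ with $C_0\le r\le24\sqrt\nu$.
Then there is a subspace $V'\supset V$ with
\[
\dim V'\le\dim V+C\nu^2r^{-2}\log^4r
\]
such that every set $E\subset\X$ with $\diam(\Pi_V^\perp E)\le R$ can be
partitioned into at most $\exp(C\nu^2r^{-4}\log^6r)$ sets $E'$, each with
$\diam(\Pi_{V'}^\perp E')\le R/2$.
\end{lemma}

\begin{proof}
Write $L_m=\log(em)$. We fix three constants in turn. First choose
$C_1\ge1$ so that the integer $k=\lceil C_1L_m\rceil$ satisfies
$2k2^{-k}\sqrt m\le c_0/32$ for every $m\ge1$. Then choose $C_0\ge24$ and
$C_2\ge1$ so that
\[
(C_1+1)\Big(\frac8{C_0}+\frac4{\sqrt{C_2}}\Big)\le\frac{c_0}{32}.
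\]

Let $m$ be the largest integer with $\sqrt m\,L_m\le r/C_0$. Then
$1\le m\le r^2/576\le\nu\le n$, and so $L_{2m}\le2\log r$. By maximality,
$\sqrt{2m}\,L_{2m}>r/C_0$. It follows that
\begin{equation}\label{EqM}
m\ge c\,r^2/\log^2r .
\end{equation}
Define
\[
K=\big\lceil\exp(C_2L_m^2\nu^2/m^2)\big\rceil,\qquad \ell=2\log K,\qquad
\lambda=\sqrt{2m\ell}=2\sqrt{m\log K}.
\]
Since $m\le\nu$, we have $\log K\le2C_2L_m^2\nu^2/m^2$. With~\eqref{EqM},
this gives
\begin{equation}\label{EqK}
\log K\le C\nu^2r^{-4}\log^6r,\qquad 4\lambda^2\le C\nu^2r^{-2}\log^4r .
\end{equation}

Apply Proposition~\ref{PropA} with $\Pi=\Pi_V^\perp$. Since
$4\alpha\sqrt m\le R$, we obtain
\[
\G_{\ell,\lambda}(T)\le8\alpha\sqrt{m\log K}+\frac{4\nu R}{m}
\le\Big(\frac8{C_0}+\frac4{\sqrt{C_2}}\Big)\frac{R\sqrt{\log K}}{L_m}=:b .
\]
Let $B$ be the matrix from Proposition~\ref{PropB}(a). Consider any set
$P\subset\Pi\X$ of $K$ points with diameter at most $R$. The set $P-P$ is
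a symmetric subset of $T$ with at most $e^\ell$ elements. Taking
$k=\lceil C_1L_m\rceil$, we conclude that
\begin{equation}\label{EqKey}
\G\big((I_d-B)P\big)=\tfrac12\,\G\big((I_d-B)(P-P)\big)
\le k\big(b+2^{-k}\lambda R\big)\le\frac{c_0}{16}\,R\sqrt{\log K}.
\end{equation}

By~\eqref{EqSud} and~\eqref{EqKey}, the set $\Pi E$ cannot contain $K$
points whose mutual distances all exceed $R/8$ in the seminorm
$v\mapsto\nt{(I_d-B)v}$. A maximal separated subset therefore splits
$\Pi E$ into fewer than $K$ pieces of diameter at most $R/4$ in this
seminorm. Let $U$ be the subspace from Proposition~\ref{PropB}(b), and set
$V'=V+U$. For every $v$, the vector $v-\Pi_U^\perp\Pi v$ lies in $V'$, so
\[
\nt{\Pi_{V'}^\perp v}\le\nt{\Pi_U^\perp\Pi v}\le2\nt{(I_d-B)\Pi v}.
\]
The preimages in $E$ of the pieces thus have the required diameter. The
bounds~\eqref{EqK} control their number and the dimension of $U$.
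\end{proof}

We can now prove the theorem. Since $\Delta>24\alpha$,
Lemma~\ref{LemCoarse} applies. It suffices to find, for each $s=r\alpha$
with $C_0\le r<\Delta/\alpha$, a subspace $V$ such that
\begin{equation}\label{EqGoal}
r\sqrt{\dim V}+r^2\sqrt{\log N(s,\Pi_V^\perp\X)}\le C\nu\log^3r .
\end{equation}
Indeed, the left side dominates the cost of $V$ at scale $s$ in the
definition of $\Psi(C_0\alpha)$.

\subsubsection{Case I}

Suppose that $r\ge12\sqrt\nu$. Then
$(8\nu/r)^2\le\nu/2\le\lfloor\nu\rfloor$, so Lemma~\ref{LemCoarse} applies
with $k=\lceil(8\nu/r)^2\rceil$. It gives a subspace $V$ with
$\dim V\le k-1\le(8\nu/r)^2$ and $N(s,\Pi_V^\perp\X)=1$. The left side
of~\eqref{EqGoal} is then at most $8\nu$.

\subsubsection{Case II}

Suppose that $r<12\sqrt\nu$, and let $r_j=24\sqrt\nu\,2^{-j}$. The
construction of Case~I at scale $12\sqrt\nu\,\alpha$ gives a subspace
$V_0$ with $\dim V_0\le\nu$ and $\diam(\Pi_{V_0}^\perp\X)\le r_0\alpha$.
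Let $i$ be the largest index with $r_i>r$.

Start from the partition of $\X$ with a single cell. For $j=0,\dots,i$,
apply Lemma~\ref{LemHalf} to $V_j$ with $R=r_j\alpha$, call the new
subspace $V_{j+1}$, and split every current cell. This is allowed because
$C_0\le r_j\le24\sqrt\nu$, and because the new subspace does not depend on
the cell. Let $V=V_{i+1}$. After projection by $\Pi_V^\perp$, each final
cell has diameter at most $r_{i+1}\alpha\le s$.

We have $2^ur<r_{i-u}\le2^{u+1}r$ for $0\le u\le i$, so the sums over $j$
are dominated by their last terms. Using also $\nu\le144\nu^2/r^2$, we get
\[
\dim V\le\nu+C\nu^2\sum_{j\le i}\frac{\log^4r_j}{r_j^2}\le C\nu^2\,\frac{\log^4r}{r^2},
\qquad
\log N(s,\Pi_V^\perp\X)\le C\nu^2\sum_{j\le i}\frac{\log^6r_j}{r_j^4}\le C\nu^2\,\frac{\log^6r}{r^4}.
\]
These two bounds imply~\eqref{EqGoal}, and the theorem follows. \qed

\section{Discussion}

We have determined the sample size needed to release any workload of
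linear queries with Euclidean error under concentrated privacy. The
answer~\eqref{EqPsi} says that a workload can be easy for only two
reasons. At each scale, part of it may be low-dimensional, and the rest
may have few distinguishable points. The same bounds hold for
$\mu$-Gaussian differential privacy~\cite{DRS} with $\rho=\mu^2/2$, since
that notion implies (P2) and our mechanism satisfies it.

Some questions remain open. Our bounds match only up to a constant
rescaling of $\alpha$ and a factor $\log^{11/2}(\Delta/\alpha)$, and we
have not tried to optimize this exponent. The lower bound relies on (P2),
so it does not cover approximate $(\varepsilon,\delta)$-privacy. We also
do not treat error in the maximum norm. The passage from localized
Gaussian widths to Kolmogorov widths does not itself involve privacy, and
it may be useful under other constraints that limit the information
released about independent records.

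\appendix

\section{Proof of Lemma~\ref{LemDec}}\label{AppDec}

Let $\kappa(\cdot\mid x)$ be the conditional law of $Z$ given $g=x$, and
let $\theta(x)$ be its mean. We construct $Z_1,\dots,Z_m$ one at a time.
Suppose that $Y=(Z_1,\dots,Z_{j-1})$ has been constructed, with
$I(g;Y)\le(j-1)\ell$. For $j=1$ the tuple $Y$ is empty.

For each of the finitely many values of $Y$, use~\eqref{EqTal} to couple
the conditional law of $g$ with $\gamma$. This produces a vector $g'$
whose conditional law given $Y$ is always $\gamma$. Hence $g'$ is
independent of $Y$, and
\[
\E\nt{g-g'}^2\le2I(g;Y)\le2m\ell .
\]
Given $(g,g',Y)$, draw $Z_j$ from $\kappa(\cdot\mid g')$. The pair
$(g',Z_j)$ has the law of the original pair $(g,Z)$, and it is independent
of $Y$. This proves~(a).

Conditionally on $Y$, the variables $g\to g'\to Z_j$ form a Markov chain.
Therefore
\[
I(g;Z_j\mid Y)\le I(g';Z_j\mid Y)=I(g';Z_j)\le\ell .
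\]
By the chain rule $I(g;Y,Z_j)\le j\ell$, which continues the induction and
proves~(b).

Finally, $\E[Z_j\mid g,g',Y]=\theta(g')$, so
\[
\E\ip{g}{Z_j}=\E\ip{g'}{\theta(g')}+\E\ip{g-g'}{\theta(g')}
\ge w-\delta\sqrt{2m\ell}
\]
by the Cauchy--Schwarz inequality. This is~(c). \qed

\section{Proof of Lemma~\ref{LemCoarse}}\label{AppCoarse}

We use Assouad's method. Let $P_0,P_1$ be laws on $\R$ with
$\KL(P_0\|P_1)\le1$. By Pinsker's inequality, their total variation
distance is at most $3/4$. Since $(y-a_0)^2+(y-a_1)^2\ge(a_0-a_1)^2/2$ for
all $y$, integrating against the minimum of the two measures gives
\begin{equation}\label{EqTwo}
\tfrac12\E_{P_0}(y-a_0)^2+\tfrac12\E_{P_1}(y-a_1)^2\ge\tfrac1{16}(a_0-a_1)^2 .
\end{equation}

Suppose that $\nu<1$. Take two constant datasets whose values are at
distance $\Delta$, and project the output onto the line through these
values. By (P2) and~\eqref{EqTwo}, we get $\alpha\ge\Delta/4$, contrary to
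assumption. Hence $\nu\ge1$.

Now fix $1\le k\le\nu$ and $x_0\in\X$. For $j=1,\dots,k$, let $x_j$ be a
point of $\X$ farthest from $x_0+\operatorname{span}(v_1,\dots,v_{j-1})$,
let $\delta_j$ be its distance from that affine subspace, and put
$v_j=x_j-x_0$. Then $\delta_1\ge\dots\ge\delta_k\ge\W_{k-1}(\X)$. We may
assume that $\delta_k>0$. The Gram--Schmidt procedure gives orthonormal
vectors $e_1,\dots,e_k$ with $\ip{v_j}{e_j}=\delta_j$.

Let $h=\lfloor\rho^{-1/2}\rfloor$. Then $h/n\ge1/(2\nu)$, $\rho h^2\le1$
and $kh\le n$. For $\xi\in\{0,1\}^k$, let $D_\xi$ be the dataset whose
$j$th block consists of $h$ copies of $x_0+\xi_jv_j$, padded with copies
of $x_0$. Flipping $\xi_j$ changes $h$ entries, and it moves
$\ip{\bar x(D_\xi)}{e_j}$ by $h\delta_j/n$. Averaging~\eqref{EqTwo} over a
uniform $\xi$ and summing over $j$ gives
\[
\alpha^2\ge\sum_{j=1}^k\E\ip{M(D_\xi)-\bar x(D_\xi)}{e_j}^2
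\ge\frac1{16}\sum_{j=1}^k\Big(\frac{h\delta_j}{n}\Big)^2
\ge\frac{k\,\delta_k^2}{64\,\nu^2}.
\]
Thus $\W_{k-1}(\X)\le\delta_k\le8\nu\alpha/\sqrt k$. \qed

\section{Proof of Corollary~\ref{CorOpt}}\label{AppAlg}

It remains to prove the claim about running time. The proof of
Theorem~\ref{ThmUp} works with any number in place of $\Psi$ for which
subspaces and sets satisfying~\eqref{EqPairs} are available. At accuracy
$C_0\alpha$, the proof of Theorem~\ref{ThmLow} builds these objects for
the number $C\nu\log^3(\Delta/\alpha)$. It uses the greedy subspaces of
Appendix~\ref{AppCoarse} and $O(\log(2\nu))$ applications of
Lemma~\ref{LemHalf}. The only step that is not explicit is the choice of
the matrix in that lemma, which we now call $B_*$.

In its place we may use any matrix $B$ with $\nF{B}\le\lambda$ such that,
for each current cell $E$, the set $\Pi E$ has a maximal $R/8$-separated
subset of fewer than $K$ points in the seminorm $\nt{(I_d-B)\,\cdot\,}$.
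We find such a matrix by stochastic subgradient descent. Put
\[
\beta=\frac{c_0}{16}R\sqrt{\log K},\qquad \eta=\frac{\beta}{dR^2},
\]
and start from $B=0$.

In each round, compute a maximal separated subset of every $\Pi E$
greedily. If all of them have fewer than $K$ points, stop. Otherwise we
have a separated set $P$ of $K$ points with Euclidean diameter at most
$R$. Fix $y_0\in P$, draw $g\sim\gamma$, and let $y\in P$ maximize
$\ip{g}{(I_d-B)y}$. Set $\Gamma=g(y-y_0)^\top$, and replace $B$ by the
projection of $B+\eta\Gamma$ onto the Frobenius ball of radius $\lambda$.

Conditionally on the past, \eqref{EqSud} and~\eqref{EqKey} give
\[
\E\ip{\Gamma}{B_*-B}_F
=\E\ip{g}{(I_d-B)(y-y_0)}-\E\ip{g}{(I_d-B_*)(y-y_0)}\ge2\beta-\beta=\beta ,
\]
and $\E\nF{\Gamma}^2\le dR^2$. Each update therefore decreases
$\nF{B-B_*}^2$ by at least $\beta^2/(dR^2)$ in expectation. This quantity
is nonnegative and starts at no more than $\lambda^2$. The expected number
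of updates is thus at most $\lambda^2dR^2/\beta^2\le Cmd\le Cnd$. Each
round takes polynomial time, and running the mechanism amounts to solving
$J$ convex quadratic programs. \qed

\end{document}
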